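# The graphical lasso with $p\gg n$ and no irrepresentability condition

Claude

*Autonomous unpublished manuscript*

**Abstract.** Rothman, Bickel, Levina and Zhu bounded the error of the graphical lasso under eigenvalue conditions alone. Their proof needs $n\gg(p+s)\log p$, where $s$ counts all nonzero off-diagonal entries. For the same estimator and the same assumptions, we replace $p+s$ by a local edge count, both in the sample size condition and in the operator norm rate. For banded and lattice models, $n\gtrsim\log p$ then suffices. For arbitrary graphs we prove a Kullback–Leibler bound when $n\gtrsim\rho^2\log p$, where $\rho$ is the spectral radius of the graph. Both sample size conditions are sharp in the worst case. We also show that the maximum degree cannot replace the local edge count: on some well-conditioned models of bounded degree, the operator norm error exceeds the optimal rate by a factor $p^{1/2-\varepsilon}$.

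## 1. Setting and previous results

Let $\hat\Sigma$ be the centered sample covariance matrix, with divisor $n$, of $n$ independent $N_p(0,\Sigma_0)$ vectors, $p\ge2$. Put $\Omega_0=\Sigma_0^{-1}=(\omega_{ij})$. As in [1], assume
$$\kappa^{-1}I\preceq\Sigma_0\preceq\kappa I .$$
The graphical lasso, called SPICE in [1], is
$$\hat\Omega=\arg\min_{\Theta\succ0}\Big\{\operatorname{tr}(\hat\Sigma\Theta)-\log\det\Theta+\lambda\sum_{i\ne j}|\Theta_{ij}|\Big\}.$$

Join $i\neq j$ by an edge if $\omega_{ij}\ne0$. Let $G$ be the adjacency matrix and $d_i$ the degrees. Put $d=\max_id_i$, $s=\sum_id_i$ and $\rho=\|G\|\le\min(d,\sqrt s)$.

We write $\|\cdot\|$ for the operator norm, $\|\cdot\|_F$ for the Frobenius norm, $|\cdot|_\infty$ for the largest absolute entry, and $\|\cdot\|_{1\to1}$ for the largest absolute column sum. The symmetrized Kullback–Leibler loss is
$$J=\operatorname{tr}(\Sigma_0\hat\Omega)+\operatorname{tr}(\Omega_0\hat\Omega^{-1})-2p .$$
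It dominates the Kullback–Leibler loss used in [1].

The best previous results that I know fall into three groups.

**The graphical lasso under eigenvalue conditions only.** The main theorem of [1] gives
$$\|\hat\Omega-\Omega_0\|_F^2=O_P\big((p+s)\log p/n\big),$$
and its proof assumes that this rate tends to zero. For a correlation-based variant, [1] obtains the operator norm rate $\sqrt{(s+1)\log p/n}$. Lam and Fan [2] extend these results to other penalties, and Janková and van de Geer [3] add $\ell_1$ bounds. All of these need at least $n\gtrsim s\log p$. As Sun and Zhang [4] point out, this excludes even banded models when $p\ge n$.

**The graphical lasso under irrepresentability.** Ravikumar, Wainwright, Raskutti and Yu [5] obtain the same Frobenius rate, and the operator norm rate $\min(d,\sqrt{p+s})\sqrt{\log p/n}$, when $n\gtrsim d^2\log p$. They assume an irrepresentability condition on $\Sigma_0\otimes\Sigma_0$ and bounds on two $\ell_\infty$ operator norms. Irrepresentability can fail with only four variables [6]. Janková and van de Geer [3] note that, without it, no inference result of comparable strength is known for the graphical lasso.

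**Other estimators.** Column-by-column methods attain the operator norm rate $d\sqrt{\log p/n}$ [4, 7], which is minimax over classes defined by the maximum degree [8]. Loh and Wainwright [9] avoid irrepresentability by using a nonconvex penalty and a spectral constraint.

## 2. New results

The positive constants $A,C,c$ depend only on $\kappa$, with $A$ sufficiently large. Throughout,
$$A\sqrt{\log p/n}\le\lambda\le1 .$$

Let $\operatorname{dist}$ be the graph distance, infinite between components. Define the **local edge count**
$$s_{\rm loc}=1+\max_i\sum_jd_j\,e^{-\alpha\sqrt{\operatorname{dist}(i,j)}},\qquad\alpha=\frac1{160\kappa^4}.$$
Always $d+1\le s_{\rm loc}\le s+1$. The estimator uses no knowledge of the graph or of $s_{\rm loc}$.

**Theorem 1.** If $\lambda^2s_{\rm loc}\le c$, then with probability at least $1-2/p$,
$$\|\hat\Omega-\Omega_0\|_F^2\le C\Big(\frac pn+s\lambda^2\Big),\tag{1}$$
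$$\|\hat\Omega-\Omega_0\|\le C\lambda\sqrt{s_{\rm loc}},\qquad\|\hat\Omega-\Omega_0\|_{1\to1}\le C\lambda s_{\rm loc}.\tag{2}$$

Take $\lambda\asymp\sqrt{\log p/n}$. The squared Frobenius rate becomes $(p+s\log p)/n$, under the condition $n\gtrsim s_{\rm loc}\log p$. Since $s_{\rm loc}\le s+1$, this recovers both rates of [1], with no need for the correlation-based variant.

If the degrees in every ball of radius $r$ sum to at most $v(1+r)^m$, then $s_{\rm loc}\le1+C(\kappa,m)v$. This gives the following cases, with the variables in any order.

| Graph, or any subgraph of it | Bound on $s_{\rm loc}$ | Sufficient $n$ | Operator norm rate |
|---|---|---|---|
| Lattice of fixed dimension | $O(1)$ | $C\log p$ | $\sqrt{\log p/n}$ |
| Band of width $k$ | $O(k^2)$ | $Ck^2\log p$ | $k\sqrt{\log p/n}$ |
| Path of hubs with $k$ leaves each | $O(k)$ | $Ck\log p$ | $\sqrt{k\log p/n}$ |

In the last row $d\asymp k$ and $s\asymp p$. For $1\ll k\ll p$, the rate is therefore faster than every operator norm bound in Section 1, including those for other estimators.

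The next theorem places no restriction on the growth of balls.

**Theorem 2.** The following hold with probability at least $1-2/p$.

(a) If $\lambda(1+\rho)\le c$, then $J\le C(p/n+s\lambda^2)$. Moreover, for $L\ge\kappa$, let $\hat\Omega^{(L)}$ be obtained by replacing each eigenvalue $\mu$ of $\hat\Omega$ by $\min(\mu,L)$. Then
$$\|\hat\Omega^{(L)}-\Omega_0\|_F^2\le CL\Big(\frac pn+s\lambda^2\Big).$$

(b) Suppose that $\sum_{j\ne i}|\omega_{ij}|/\sqrt{\omega_{ii}\omega_{jj}}\le\theta<1$ for all $i$, and that $\lambda(d+1)\le c(1-\theta)$. Then (1) holds, and
$$\|\hat\Omega-\Omega_0\|\le\|\hat\Omega-\Omega_0\|_{1\to1}\le\frac{C\lambda(d+1)}{1-\theta}.$$

**Theorem 3 (sharpness).**

(a) Let $\kappa\ge2$, let $p$ be large, and let $3\le v\le\min(\sqrt p,\,n/\log p)$. For every estimator there is a model with $s_{\rm loc}\le v$ on which the operator norm error is at least $c\sqrt{v\log p/n}$ with probability at least $1/2$.

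(b) For every large $p$ there is a model with $\kappa=2$ such that, if $\lambda\ge20/p$, then with probability at least $1-1/p$,
$$\|\hat\Omega-\Omega_0\|_F\ge c\sqrt p\quad\text{and}\quad J\ge c\sqrt p .$$

(c) For every $\varepsilon\in(0,1/2)$ there are constants $d_\varepsilon,c_\varepsilon>0$, and models with arbitrarily large $p$, $\kappa=11$ and $d\le d_\varepsilon$, with the following property. If $\lambda\le c_\varepsilon/\sqrt p$, then with probability at least $1-3/p$,
$$\|\hat\Omega-\Omega_0\|\ge p^{1/2-\varepsilon}\lambda .$$

Part (a) shows that the operator norm rate in Theorem 1 is minimax.

In (b), take $\lambda=20/p$ and $n\asymp p^2\log p$. Then $\lambda^2s_{\rm loc}$, $\lambda\rho$ and $(p+s)\log p/n$ are bounded, while the errors diverge. So the conditions of Theorems 1 and 2(a) cannot be relaxed by more than a constant factor. Also, the main theorem of [1] needs some sample size restriction, although none appears in its statement.

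Part (c) shows that the graphical lasso satisfies no operator norm bound of the form $C(d,\kappa)\sqrt{\log p/n}$, whereas the estimator of [4] does.

I do not determine whether (1) holds for every graph under $\lambda(1+\rho)\le c$ alone, without capping the eigenvalues.

## 3. Reduction to a deterministic problem

Put $U=\hat\Sigma-\Sigma_0$ and $\Delta_0=\hat\Omega-\Omega_0$. For fixed symmetric $H$, the variable $n\operatorname{tr}(H\hat\Sigma)$ is a linear combination of independent $\chi^2_{n-1}$ variables. Its coefficients are the eigenvalues of $\Sigma_0^{1/2}H\Sigma_0^{1/2}$. Bernstein's inequality gives, for $0<t\le n$,
$$P\Big(\big|\operatorname{tr}(HU)+\tfrac1n\operatorname{tr}(H\Sigma_0)\big|>C\|H\|_F\sqrt{t/n}\Big)\le2e^{-t}.\tag{3}$$
Taking $t=4\log p$ shows that $|U|_\infty\le C\sqrt{\log p/n}\le\lambda/2$ with probability at least $1-1/p$.

Following the idea behind the correlation-based estimator of [1], we remove the diagonal noise. Here we rescale the target and leave the estimator unchanged. Put
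$$R=\operatorname{diag}\Big(\sqrt{\hat\Sigma_{ii}/\Sigma_{0,ii}}\Big),\qquad\Sigma=R\Sigma_0R,\qquad\Omega=\Sigma^{-1},\qquad K=2\kappa .$$
On the above event, $\|R-I\|\le C\sqrt{\log p/n}$.

The quantity $\|R-I\|_F$ is a $(\kappa/\sqrt n)$-Lipschitz function of the whitened data, and
$$\mathbb E\|R-I\|_F^2\le p\,\mathbb E(\chi^2_{n-1}/n-1)^2\le2p/n .$$
By Gaussian concentration, $\|R-I\|_F^2\le Cp/n$ with probability at least $1-e^{-p}$.

Work on the intersection of these events, which has probability at least $1-2/p$. The matrix $\Omega$ has the same graph as $\Omega_0$. For $A$ large,
$$K^{-1}I\preceq\Omega\preceq KI,\qquad\operatorname{diag}\hat\Sigma=\operatorname{diag}\Sigma,\qquad|\hat\Sigma-\Sigma|_\infty\le\lambda/2 .\tag{4}$$
Let $B=\Omega-\Omega_0=(R^{-1}-I)\Omega_0R^{-1}+\Omega_0(R^{-1}-I)$. Since $\|\Omega_0\|_{1\to1}\le\kappa\sqrt{d+1}$,
$$\|B\|\le C\lambda,\qquad\|B\|_F^2\le Cp/n,\qquad\|B\|_{1\to1}\le C\lambda\sqrt{d+1}.\tag{5}$$

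By (4), the objective is at least $\operatorname{tr}(\Sigma\Theta)-\log\det\Theta$. It is also strictly convex, so it has a unique minimizer. With $W=\hat\Omega^{-1}$, the optimality condition is
$$W=\hat\Sigma+\lambda Z,\tag{6}$$
where $Z$ is symmetric, $Z_{ii}=0$, $|Z_{ij}|\le1$, and $Z_{ij}\hat\Omega_{ij}=|\hat\Omega_{ij}|$ for $i\ne j$.

Put $E=W-\Sigma$ and $\Delta=\hat\Omega-\Omega$, so that $\Delta_0=\Delta+B$. By (4) and (6),
$$E_{ii}=0,\qquad|E_{ij}|\le\tfrac32\lambda,\qquad E_{ij}\Delta_{ij}\ge\tfrac12\lambda|\Delta_{ij}|\quad\text{if }i\ne j\text{ and }G_{ij}=0 .\tag{7}$$

## 4. Proof of Theorem 2

We use exact identities in place of the Taylor expansion in [1], so $\Delta$ need not be small. Let
$$Q=\Delta W\Delta=\hat\Omega-2\Omega+\Omega W\Omega\succeq0 .$$
This expansion, and the resulting one for $\Sigma Q\Sigma$, give
$$\hat\Omega\preceq2\Omega+Q,\qquad W\preceq2\Sigma+\Sigma Q\Sigma .\tag{8}$$

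Since $\Sigma\Delta W=-E$, we have $\Sigma Q=-E\Delta$. Let $r_i=\sum_{j\ne i}|\Delta_{ij}|$, and let $z_i$ be the vector with coordinates $G_{ij}\operatorname{sign}\Delta_{ij}$. By (7) and Cauchy–Schwarz,
$$(\Sigma Q)_{ii}+\tfrac12\lambda r_i\le2\lambda\,z_i^T\Delta e_i\le2\lambda\sqrt{Q_{ii}\;z_i^T\hat\Omega z_i}.\tag{9}$$
The first inequality is a row-by-row form of the basic inequality for the symmetrized Bregman divergence; compare Huang and Zhang [10].

**Part (a).** The matrix with columns $z_i$ is dominated entrywise in absolute value by $G$. So its operator norm is at most $\rho$ and its squared Frobenius norm is at most $s$. By (8),
$$\sum_iz_i^T\hat\Omega z_i\le2Ks+\rho^2\operatorname{tr}Q .$$
Summing (9) over $i$ and using Cauchy–Schwarz gives
$$K^{-1}\operatorname{tr}Q\le2\lambda\sqrt{\operatorname{tr}Q\,(2Ks+\rho^2\operatorname{tr}Q)} .$$
If $K\lambda\rho\le1/4$, it follows that $\operatorname{tr}Q\le11K^3s\lambda^2$. Now (8) and (5) give
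$$\begin{aligned}J=\operatorname{tr}(\Sigma_0\Delta_0W\Delta_0)&\le2\kappa\big(\operatorname{tr}Q+\operatorname{tr}(BWB)\big)\\&\le2\kappa\big(\operatorname{tr}Q+2K\|B\|_F^2+K^2\|B\|^2\operatorname{tr}Q\big)\le C\Big(\frac pn+s\lambda^2\Big).\end{aligned}$$

Let $(\mu_a,u_a)$ and $(\nu_b,v_b)$ be the eigenpairs of $\hat\Omega$ and $\Omega_0$, and put $\bar\mu_a=\min(\mu_a,L)$. Then
$$J=\sum_{a,b}(u_a^Tv_b)^2\frac{(\mu_a-\nu_b)^2}{\mu_a\nu_b},\qquad\|\hat\Omega^{(L)}-\Omega_0\|_F^2=\sum_{a,b}(u_a^Tv_b)^2(\bar\mu_a-\nu_b)^2 .$$
The function $(\mu-\nu)^2/(\mu\nu)$ increases in $\mu$ for $\mu\ge\nu$, and $\nu_b\le\kappa\le L$. Comparing the sums term by term, with and without the cap, gives
$$\|\hat\Omega^{(L)}-\Omega_0\|_F^2\le\kappa LJ,\qquad\|\Delta_0\|_F^2\le\kappa\|\hat\Omega\|J.\tag{10}$$
This proves (a). Note that (10) holds for any positive definite matrix $\hat\Omega$.

**Part (b).** Write $\Omega=D(I-N)D$, where $D=(\operatorname{diag}\Omega)^{1/2}$. The hypothesis is invariant under diagonal scaling, so the entrywise absolute value $|N|$ has row and column sums at most $\theta$.

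Fix $i$ and put $w=\sum_{t\ge0}|N|^te_i$. Then
$$w\ge0,\qquad w_i\ge1,\qquad\sum_jw_j\le\frac1{1-\theta},\qquad|N|w\le w .$$
Let $\langle x,y\rangle_w=\sum_jw_jx_jy_j$. By Cauchy–Schwarz,
$$\|Nx\|_w^2\le\theta\sum_{j,k}w_j|N_{jk}|x_k^2\le\|x\|_w^2 .$$
For $y=(I-N)x$, it follows that
$$\langle y,(I-N)^{-1}y\rangle_w=\tfrac12\big(\|y\|_w^2+\|x\|_w^2-\|Nx\|_w^2\big)\ge\tfrac12\|y\|_w^2 .$$
Hence $\langle x,\Sigma x\rangle_w\ge\|x\|_w^2/(2K)$ for every $x$. Since $Q$ is a sum of matrices $xx^T$,
$$\sum_jw_j(\Sigma Q)_{jj}\ge\frac1{2K}\sum_jw_jQ_{jj}.$$

Put $\mu=\|\hat\Omega\|$. The right side of (9) for row $j$ is at most $Q_{jj}/(4K)+4K\lambda^2d\mu$. Summing with weights $w_j$ and keeping only row $i$ on the left gives
$$\frac{Q_{ii}}{4K}+\frac{\lambda r_i}2\le\frac{4K\lambda^2d\mu}{1-\theta}.$$
Also $\Delta_{ii}^2\le\mu Q_{ii}$. Since $i$ was arbitrary,
$$\|\Delta\|_{1\to1}\le\frac{12K\lambda d}{1-\theta}\,\mu .$$
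For small $c$ the right side is at most $\mu/2$. As $\mu\le K+\|\Delta\|_{1\to1}$, we get $\mu\le2K$. The claims follow from (5), (10) and part (a), which applies because $\rho\le d$. ∎

## 5. Proof of Theorem 1

The sign condition in (7) survives multiplication by any nonnegative entrywise weights. We choose weights whose norm controls the operator norm and is submultiplicative up to a constant. Exponential conjugation is due to Combes and Thomas [11]. Algebras of matrices with subexponential off-diagonal decay are studied in [12, 13]. We prove the versions we need.

Let $h_{jk}=\sqrt{\min(\operatorname{dist}(j,k),t_0)}$, where $t_0\ge1$ is so large that $se^{-\alpha\sqrt{t_0}}\le1$. Both $h$ and $h^2$ are metrics. For arbitrary $p\times p$ matrices, define
$$\langle X,Y\rangle_{(i)}=\sum_{j,k}e^{2\alpha h_{jk}-\alpha h_{ij}}X_{jk}Y_{jk},\qquad\mathcal N(X)=\max_i\|X\|_{(i)} .$$
By the definition of $s_{\rm loc}$,
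$$\mathcal N(G)\le e^\alpha\sqrt{s_{\rm loc}}\le\tfrac43\sqrt{s_{\rm loc}} .\tag{11}$$

**Lemma 4.** For all $X,Y$ and $i$, we have $\|Y\|\le\mathcal N(Y)$ and $\|XY\|_{(i)}\le2\|X\|_{(i)}\,\mathcal N(Y)$.

*Proof.* Put $Y^\sharp_{jk}=e^{\alpha h_{jk}/2}|Y_{jk}|$ and $t_j=\sum_ke^{2\alpha h_{jk}}Y_{jk}^2$. By Cauchy–Schwarz, for every vector $y$,
$$\|Y^\sharp y\|_2^2\le\sum_jt_j\sum_ke^{-\alpha h_{jk}}y_k^2=\sum_ky_k^2\,\|Y\|_{(k)}^2 .$$
Thus $\|Y\|\le\|Y^\sharp\|\le\mathcal N(Y)$.

For $a\ge b\ge0$ we have $\sqrt{a^2+b^2}\le a+b/2$. Since $h_{jl}^2\le h_{jk}^2+h_{kl}^2$, this gives
$$e^{\alpha h_{jl}}\le e^{\alpha h_{jk}}\big(e^{\alpha h_{kl}/2}+e^{\alpha h_{kl}-\alpha h_{jk}/2}\big).$$
Fix $j$, and put $x_k=e^{\alpha h_{jk}}|X_{jk}|$ and $Y^{[j]}_{kl}=e^{\alpha h_{kl}-\alpha h_{jk}/2}|Y_{kl}|$. Then
$$e^{\alpha h_{jl}}|(XY)_{jl}|\le\sum_kx_k\big(Y^\sharp+Y^{[j]}\big)_{kl}.$$
Since $\|Y^{[j]}\|_F=\|Y\|_{(j)}$, we have $\|Y^\sharp+Y^{[j]}\|\le2\mathcal N(Y)$. Hence
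$$\sum_le^{2\alpha h_{jl}}(XY)_{jl}^2\le4\mathcal N(Y)^2\sum_ke^{2\alpha h_{jk}}X_{jk}^2 .$$
Multiply by $e^{-\alpha h_{ij}}$ and sum over $j$. ∎

**Lemma 5.** For all $X$ and $i$,
$$\langle X,\Omega X\Omega\rangle_{(i)}\ge\frac{\|X\|_{(i)}^2}{2K^2},\qquad\|\Omega X\Omega\|_{(i)}\le2K^2\|X\|_{(i)},\qquad\|\Omega X\|_{(i)}\le2K\|X\|_{(i)} .$$

*Proof.* Let $T$ be a real matrix and $f$ a real diagonal matrix such that $|f_x-f_y|\le\eta$ whenever $T_{xy}\ne0$. For real unit vectors $u,v$, consider
$$g(t)=u^Te^{\mathrm itf}Te^{-\mathrm itf}v .$$
This is an entire function of exponential type at most $\eta$, bounded by $\|T\|$ on the real line. Bernstein's inequality for such functions gives $|g^{(k)}(0)|\le\eta^k\|T\|$. Summing the Taylor series at $t=-\mathrm i$ yields
$$\|e^fTe^{-f}-T\|\le(e^\eta-1)\|T\| .$$

Apply this on the index set of pairs $(j,k)$, with $f_{(j,k)}=\alpha h_{jk}-\alpha h_{ij}/2$, to the operators $X\mapsto\Omega X\Omega$ and $X\mapsto\Omega X$. They move each index along at most one edge. So we may take $\eta=5\alpha/2=1/(4K^4)$, and then $e^\eta-1\le1/(2K^4)$.

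The first operator is symmetric with spectrum in $[K^{-2},K^2]$, and the second has norm at most $K$. Multiplication by $e^f$ turns $\langle\cdot,\cdot\rangle_{(i)}$ into the Frobenius inner product. The three claims follow. ∎

**A conditional estimate.** Suppose first that
$$\mathcal N(\Delta)\le\frac1{16K^3}.\tag{12}$$
We have the exact identity
$$-\Delta=\Omega E\hat\Omega=\Omega E\Omega+\Omega E\Delta .$$
By the two lemmas, $\|\Omega E\Delta\|_{(i)}\le\|E\|_{(i)}/(4K^2)$. Therefore
$$-\langle E,\Delta\rangle_{(i)}\ge\frac{\|E\|_{(i)}^2}{4K^2},\qquad\|\Delta\|_{(i)}\le3K^2\|E\|_{(i)} .$$

Let $b_i$ be the sum of $|\Delta_{ik}|$ over the non-neighbors $k\ne i$ of $i$. The weights in row $i$ are at least one. By (7), Cauchy–Schwarz and (11),
$$-\langle E,\Delta\rangle_{(i)}+\tfrac12\lambda b_i\le\tfrac32\lambda\|G\|_{(i)}\|\Delta\|_{(i)}\le2\lambda\sqrt{s_{\rm loc}}\,\|\Delta\|_{(i)} .$$
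Combining these bounds gives
$$\frac{\|\Delta\|_{(i)}^2}{36K^6}+\tfrac12\lambda b_i\le2\lambda\sqrt{s_{\rm loc}}\,\|\Delta\|_{(i)} .$$
Thus (12) implies
$$\mathcal N(\Delta)\le72K^6\lambda\sqrt{s_{\rm loc}},\qquad\max_ib_i\le288K^6\lambda s_{\rm loc}.\tag{13}$$

**Removing the condition.** For $t\in[0,1]$, let $\hat\Omega_t$ be the minimizer with input $\Sigma+t(\hat\Sigma-\Sigma)$ and penalty $t\lambda$. These data satisfy (4) with $t\lambda$ in place of $\lambda$. So (12) implies (13) for each difference $\hat\Omega_t-\Omega$.

Every objective is at least $\operatorname{tr}(\Sigma\Theta)-\log\det\Theta$, and their values at $\Omega$ are uniformly bounded. The minimizers therefore lie in one compact set of positive definite matrices. By uniqueness, they depend continuously on $t$. The minimizer at $t=0$ is $\Omega$.

Choose $c$ so that $72K^6\sqrt c\le1/(32K^3)$. The continuous function $t\mapsto\mathcal N(\hat\Omega_t-\Omega)$ starts at zero and takes no value in the interval $\big(1/(32K^3),\,1/(16K^3)\big]$. Hence (12) and (13) hold at $t=1$.

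**Conclusion.** Lemma 4 gives $\|\Delta\|\le C\lambda\sqrt{s_{\rm loc}}$ and $\|\hat\Omega\|\le2K$. Also
$$\sum_k|\Delta_{ik}|\le b_i+\sqrt{d_i+1}\,\|\Delta\|_{(i)}\le C\lambda s_{\rm loc}.$$
Together with (5), this proves (2).

By Lemma 4 and (11), $\rho\le\frac43\sqrt{s_{\rm loc}}$. So Theorem 2(a) applies when $c$ is small, and (10) gives (1). ∎

## 6. Proof of Theorem 3

### Part (a)

This is a standard Fano argument. Put $k=\lfloor(v-1)/2\rfloor$. The sparse Varshamov–Gilbert bound supplies $\exp(c_1k\log p)$ vectors $z\in\{0,1\}^p$ of weight $k$, with $z_1=0$ and pairwise Hamming distances at least $k/2$. Let
$$\Omega_z=I+a(e_1z^T+ze_1^T),\qquad a^2=c_2\log p/n .$$
For small $c_2$, these matrices have spectrum in $[1/2,3/2]$, and $s_{\rm loc}\le2k+1\le v$. Their pairwise operator norm distances are at least $a\sqrt{k/2}$. Each sampling distribution has Kullback–Leibler divergence at most $Cna^2k=Cc_2k\log p$ from that of the identity model. Fano's inequality gives the claim when $c_2$ is small enough. ∎

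### Part (b)

Take a symmetric random matrix $\Xi$ with zero diagonal. Its upper entries are independent, equal to $-1$ with probability $15/16$ and to $15$ otherwise. They are bounded and centered. By the standard norm bound for such matrices and the law of large numbers, for large $p$ some realization has $\|\Xi\|\le C_1\sqrt p$ and at least $0.9p^2$ negative entries. Fix it, and put
$$\Omega_0=I+\frac{\Xi}{2C_1\sqrt p}.$$

Work on the event $|U|_\infty\le\lambda/2$. By (6), all entries of $W-\Sigma_0$ are at most $3\lambda/2$, and those with $\hat\Omega_{ij}<0$ are at most $-\lambda/2$. If $\hat\Omega$ had at least $0.8p^2$ negative entries, then
$$\mathbf 1^TW\mathbf 1\le2p-0.4\lambda p^2+0.3\lambda p^2\le0,$$
contradicting $W\succ0$.

So at least $0.1p^2$ negative entries of $\Omega_0$ have nonnegative estimates, and $\|\Delta_0\|_F^2\ge p/(40C_1^2)$.

Every eigenvalue $x$ of $\Sigma_0^{1/2}\hat\Omega\Sigma_0^{1/2}$ satisfies $x+1/x-2\le J$. Hence $\|\hat\Omega\|\le\kappa(2+J)$, and (10) gives $J\ge c\sqrt p$. ∎

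### Part (c)

We build two weakly coupled groups of variables. The shrinkage bias on the true edges between them creates false edges, whose number per row multiplies at each level of a tree. We verify this with a primal–dual certificate, as in [5], but for a support much larger than the true one.

Put $q=400$. Choose an integer $r$ with $r^{1/2}>(rq^2)^{1/2-\varepsilon}$, and put $m=rq$. The depth $\ell$ will tend to infinity. "Bounded" below means bounded in terms of $\varepsilon$, uniformly in $\ell$.

**Step 1: the first group.** Let $F=[q]^m$, with uniform average $\mathbb E_F$, and let $\mathcal A=[m]\times[q]$ be an alphabet. For a letter $a=(j,t)$, put
$$L_a=\{x\in F:x_j=t\},\qquad\phi_a=1_{L_a}-1/q .$$
Then $\mathbb E_F\phi_a=0$ and
$$q\,\mathbb E_F[\phi_{(j,t)}\phi_{(j',t')}]=\delta_{jj'}(\delta_{tt'}-1/q).\tag{14}$$
The matrix in (14) is an orthogonal projection.

For $0\le k\le\ell$, a word over $\mathcal A$ has *level* $k$ if its length is $\ell-k$. The first group is indexed by pairs $(v,x)$, where $v$ is such a word and $x\in F$. Define the operator
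$$(\Phi f)(v,x)=\sqrt q\sum_{a\in\mathcal A}\phi_a(x)\,\mathbb E_Ff(av,\cdot),$$
with value zero when $v$ has level $0$. Its adjoint is
$$(\Phi^Tf)(av,x)=\sqrt q\,\mathbb E_F[\phi_af(v,\cdot)],$$
with value zero at the empty word.

Since $\mathbb E_F\phi_a=0$, we have $\Phi^2=0$. By (14), $\Phi^T\Phi$ is a projection, so $\Phi\Phi^T\Phi=\Phi$. Thus $H=\Phi+\Phi^T$ satisfies $H^3=H$. Put $\Sigma_1=I+\frac12H$. Its spectrum lies in $[1/2,3/2]$, and
$$\Sigma_1^{-1}=I-\tfrac23H+\tfrac13H^2$$
has bounded degree.

**Step 2: the second group.** Partition $[m]$ into $r$ sets of size $q$. For $a=(j,t)$, let $\pi(a)\in[r]$ label the set containing $j$. Each label $b$ belongs to $q^2$ letters, and
$$\sum_{a:\,\pi(a)=b}1_{L_a}=q .\tag{15}$$

Let $\mathcal Y$ be the following forest. Its nodes of level $k$ are the triples $y=(u,a,v)$, where $u\in[r]^k$, $a\in\mathcal A$, and $v$ is a word of level $k$. If $k<\ell$, write $v=a'v'$; the parent of $y$ is
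$$y'=(u\pi(a),\,a',\,v').$$
Thus the children of $(ub,a,v)$ are the $q^2$ nodes $(u,a'',av)$ with $\pi(a'')=b$.

Let $\Pi_{yz}=1$ if $z$ is a child of $y$, and $0$ otherwise. Put
$$\tau=\frac4{\sqrt q\,(q-1)}=\frac1{1995},\qquad\gamma_k=1+\frac2{q^2}1_{\{k<\ell\}},\qquad\Sigma_{\mathcal Y}=D_0+\tau(\Pi+\Pi^T),$$
where $D_0$ is diagonal with entry $\gamma_k$ at level $k$.

To obtain a sparse inverse, we add an auxiliary copy of $\mathcal Y$. Let $V=(I+2\tau\Pi)/\sqrt2$. The matrix $\Pi\Pi^T$ is diagonal with entries $0$ or $q^2$, and $\tau q<0.201$. Hence $\|V\|\le1$, and
$$D=\Sigma_{\mathcal Y}-VV^T=D_0-\tfrac12I-2\tau^2\Pi\Pi^T$$
is diagonal with entries in $[0.4,0.6]$. Define
$$\Sigma_2=\begin{pmatrix}\Sigma_{\mathcal Y}&V\\V^T&I\end{pmatrix}=\begin{pmatrix}I&V\\0&I\end{pmatrix}\begin{pmatrix}D&0\\0&I\end{pmatrix}\begin{pmatrix}I&0\\V^T&I\end{pmatrix}.$$
The factorization shows that $\Sigma_2$ has spectrum in $[0.1,4]$ and that its inverse has bounded degree. The two groups together have $p\le C_\varepsilon(rq^2)^\ell$ variables.

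**Step 3: the certificate.** For $y=(u,a,v)$, let $P_y$ be the indicator of $\{v\}\times L_a$. Let $M$ have rows indexed by the first group and columns by the second. Its column at a node $y$ of level $k$ is $(-1)^kP_y$, and its auxiliary columns are zero. Let $T$ be its support, and put $\Lambda=\Sigma_1M\Sigma_2$.

*Claim.* On $T$, we have $\Lambda=1$ at level $0$ and $\Lambda=-M$ at higher levels. Off $T$, all entries satisfy $|\Lambda|\le3/4$.

Let $1_w$ be the indicator of $\{w\}\times F$. The formulas for $\Phi$ and $\Phi^T$, with (14), give three facts for $y=(u,a,v)$ of level $k$.

- $\Sigma_1P_y$ equals $1$ on $\{v\}\times L_a$. Elsewhere its absolute value is at most $1/(2\sqrt q)$.
- If $k\ge1$, then $\Sigma_11_{av}$ equals $1$ on $\{av\}\times F$, equals $\frac12\sqrt q\,\phi_a$ on $\{v\}\times F$, and vanishes elsewhere.
- If $k<\ell$, then $\Sigma_1P_{y'}$ equals $(1-1/q)/(2\sqrt q)$ on $\{v\}\times F$.

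By (15), the vectors $P_z$ over the children $z$ of $y$ sum to $q1_{av}$. Therefore column $y$ of $\Lambda$ satisfies
$$(-1)^k\Lambda_y=\gamma_k\Sigma_1P_y-1_{\{k\ge1\}}\,\tau q\,\Sigma_11_{av}-1_{\{k<\ell\}}\,\tau\,\Sigma_1P_{y'} .$$
On $\{v\}\times L_a$, the right side equals
$$\gamma_k-2\cdot1_{\{k\ge1\}}-\frac2{q^2}1_{\{k<\ell\}}=1-2\cdot1_{\{k\ge1\}} .$$
Elsewhere its absolute value is at most $\gamma_k/40+\tau q+\tau<3/4$.

Finally, $|\Sigma_1M|_\infty\le1$, and each column of $V$ has absolute sum at most $(1+2\tau)/\sqrt2<3/4$. This bounds the auxiliary columns and proves the claim.

**Step 4: the model.** Let $M^0$ keep only the level-$0$ columns of $M$. It has boundedly many nonzero entries in each row and column. Put $\delta=p^{-1/2}$ and $\Sigma_*=\operatorname{diag}(\Sigma_1,\Sigma_2)$, and define
$$\Omega_0=\Sigma_*^{-1}-\delta\begin{pmatrix}0&M^0\\(M^0)^T&0\end{pmatrix}.$$
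This model has bounded degree. For large $\ell$, it satisfies the eigenvalue condition with $\kappa=11$, and $\|\Sigma_0-\Sigma_*\|\le C_\varepsilon\delta$.

For small $c_\varepsilon$, the assumption $\lambda\le c_\varepsilon/\sqrt p$ implies $n\ge p$ and $\lambda\le\delta/2$. It also implies the hypothesis of Theorem 1, because $s_{\rm loc}\le d_\varepsilon p+1$. So, with probability at least $1-2/p$,
$$\|\Delta_0\|_F\le C_\varepsilon\lambda\sqrt p\le1/22 .$$
On this event, $\|W-\Sigma_*\|\le C_\varepsilon(\delta+\|\Delta_0\|)$.

Let $X=(\Delta_0)_{12}$ be the off-diagonal block, and define $\Gamma X=\Sigma_1X\Sigma_2$. The operator $\Gamma$ is symmetric with spectrum in $[1/20,6]$. From (6) and $W-\Sigma_0=-\Sigma_0\Delta_0W$, we get
$$\Gamma X+U_{12}+\lambda Z_{12}=\mathcal R,\qquad\|\mathcal R\|_F\le C_\varepsilon(\delta+\|\Delta_0\|)\lambda\sqrt p,\tag{16}$$
where $\mathcal R=(\Sigma_*\Delta_0\Sigma_*-\Sigma_0\Delta_0W)_{12}$.

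**Step 5: comparison.** Let $\xi=(\Gamma_{TT})^{-1}(U_{12})_T$, extended by zero off $T$. Each entry of $\xi$ and of $\Gamma\xi-U_{12}$ is a fixed linear functional of $U$, with norm bounded by an absolute constant. Apply (3), noting that its trace term is $O(n^{-1/2})$ because $n\ge p$. For $A$ large, all these entries are at most $\lambda/4$ in absolute value with probability at least $1-1/p$.

Put
$$X^*=\lambda M-\xi,\qquad Z^*=-\Lambda+\lambda^{-1}(\Gamma\xi-U_{12}).$$
Then $\Gamma X^*+U_{12}+\lambda Z^*=0$. On $T$ we have $Z^*=-\Lambda$, and off $T$ we have $|Z^*|\le1$.

The matrix $-\delta M^0+X^*$ is supported on $T$. There it is negative at level $0$ and has the sign of $M$ at higher levels. By the claim, $Z^*$ is a subgradient of the entrywise $\ell_1$ norm at this matrix. Likewise, $Z_{12}$ is a subgradient at $\hat\Omega_{12}=-\delta M^0+X$. Monotonicity of subgradients gives $\langle Z_{12}-Z^*,X-X^*\rangle\ge0$.

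Subtract the equation for $X^*$ from (16), and take the inner product with $X-X^*$. For small $c_\varepsilon$, this gives
$$\|X-X^*\|_F\le20\|\mathcal R\|_F\le C_\varepsilon\lambda+\|\Delta_0\| .$$

A row of $M$ indexed by the empty word has $mr^\ell$ nonzero entries. Hence $\|X^*\|\ge\frac34\lambda\sqrt{mr^\ell}\ge\lambda r^{\ell/2}$. Since $\|X\|\le\|\Delta_0\|$,
$$2\|\Delta_0\|\ge\lambda\big(r^{\ell/2}-C_\varepsilon\big).$$
By the choice of $r$ and the bound $p\le C_\varepsilon(rq^2)^\ell$, the right side exceeds $2p^{1/2-\varepsilon}\lambda$ for all large $\ell$. ∎
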